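\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\title{On equidecompositions\\ by an arbitrary dense group of motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A disc and a square of the same area are equidecomposable, even with Borel
pieces. The known proofs, like their measurable counterparts on the sphere,
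need well chosen motions: they rest on a Diophantine condition or on a
spectral gap. We show that density is enough. In the Euclidean, spherical or
hyperbolic space of dimension $n\geq2$, two bounded sets with the same positive
volume and with boundaries of Minkowski dimension less than $n$ are
equidecomposable by every dense group of motions. The pieces satisfy the same
boundary condition, they are Borel if the two sets are, and their number is
bounded independently of the group. In particular, the circle can be squared
within any group of plane motions which contains an irrational rotation and
fixes no point.
\end{abstract}

{\small\noindent\textbf{Keywords:} Circle squaring; equidecomposition; dense
subgroups; integer flows\\
\textbf{AMS-MSC:} 52B45; 28A75; 03E15; 22F30}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $M$ be one of the spaces $\R^n$, $\Sp^n$, $\Hy^n$, let $\mu$ be its volume,
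and let $G$ be its group of \emph{motions}, that is, of orientation preserving
isometries. Given a subgroup $\Gamma$ of $G$, two sets $A,B\subset M$ are
\emph{$\Gamma$-equidecomposable} if
$$
A=A_1\sqcup\cdots\sqcup A_N
\quad\text{and}\quad
B=\gamma_1A_1\sqcup\cdots\sqcup\gamma_NA_N
$$
for some pieces $A_i$ and some $\gamma_i\in\Gamma$. We say that a set has
\emph{small boundary} if it is bounded and its boundary has upper Minkowski
dimension less than $n$. Such a set is Jordan measurable. We refer to
\cite{TW} for the history of the subject. This paper is about the following
question: for which groups $\Gamma$ is volume the only obstruction to a
measurable equidecomposition of such sets?

\subsection*{The case of translations}

Answering a question of Tarski, Laczkovich proved in \cite{L90,L92} that two
subsets of $\R^n$ with small boundary and the same positive volume are
equidecomposable by translations. The pieces were made measurable by Grabowski,
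M\'ath\'e and Pikhurko \cite{GMP17}, and Borel by Marks and Unger \cite{MU17}.
M\'ath\'e, Noel and Pikhurko \cite{MNP} obtained Borel pieces with small
boundary, and Unger, Varadarajan and Weilacher \cite{UVW} obtained pieces which
are both $F_\sigma$ and $G_\delta$.

In these works the translations are drawn at random, so that their orbits have
small discrepancy. Suitable algebraic irrational vectors may also be used
\cite{MU25}. Some condition on the group is necessary, since Gardner
\cite{Gardner} showed that a locally discrete group of isometries cannot square
the circle. Nor is it enough for a group of translations to be dense in $\R^n$:
a tuple of vectors which is generic in the sense of Baire does not work, see
proposition \ref{pr:translations}.

\subsection*{The case of a spectral gap}

On $\Sp^n$ and $\Hy^n$ with $n\geq2$, and on $\R^n$ with $n\geq3$, there are
paradoxical decompositions, and the whole difficulty lies in the regularity of
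the pieces. It is shown in \cite{GMP22} that if a dense group $\Gamma$ acts with
a local spectral gap, then bounded measurable sets with non-empty interior and
the same volume are $\Gamma$-equidecomposable with measurable pieces, up to null
sets. Such a gap is known under algebraicity assumptions on the entries of
$\Gamma$, see \cite{BG,BdS,BISG,BI}. It is a well known conjecture that every
dense subgroup of $SO(3)$ has a spectral gap. This conjecture predicts that every
such subgroup measurably equidecomposes a spherical cap and a spherical square of
the same area. As far as we know, this prediction had not been proved.

\subsection*{Arbitrary dense groups}

Our aim is to remove the arithmetic and spectral assumptions in all three
geometries. It turns out that finitely many open conditions on the group
suffice.

\begin{thm}[Equidecomposition by approximate motions]\label{th:main}
Let $n\geq2$, and let $A,B\subset M$ have small boundary and satisfy
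$\mu(A)=\mu(B)>0$. There exist an integer $N$ and non-empty open sets
$\cO_1,\ldots,\cO_p\subset G$ with the following property. If a subgroup
$\Gamma$ of $G$ meets every $\cO_i$, and in particular if $\Gamma$ is dense in
$G$, then $A$ and $B$ are $\Gamma$-equidecomposable with at most $N$ pieces, all
with small boundary. If $A$ and $B$ are Borel, or are both $F_\sigma$ and
$G_\delta$, then so are the pieces.
\end{thm}

The proof uses no equidistribution estimate. We consider a few motions which, on
a small ball, are close to prescribed translations and rotations. They allow us
to match most of two given subsets of the ball. Suitable words in these motions
form systems of the same kind on many much smaller balls, to which we hand over
what is left. The words become arbitrarily long as the process goes on. The main
point is to arrange that the sets through which they pass are disjoint. The
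infinite process then defines a bounded integer flow for the initial motions,
and such a flow yields a finite equidecomposition.

Two ingredients are borrowed. The use of bounded integer flows as an
intermediate step is due to Marks and Unger \cite{MU17}. The contraction produced
by commutators with a small rotation goes back to Bieberbach and Zassenhaus, and
commutators are used to improve approximations in the Solovay--Kitaev algorithm
\cite{DN}. We prove below all that we need.

Section \ref{se:facts} collects simple facts on polytopes and flows. Section
\ref{se:stations}, which is the core of the paper, constructs the
self-reproducing systems of motions. Section \ref{se:reduction} describes one
step of the matching, and section \ref{se:proof} proves theorem \ref{th:main}.
Section \ref{se:conseq} draws the consequences for the plane and the two-sphere.

\section{Elementary properties of polytopes and flows}
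\label{se:facts}

A \emph{polytope} is a bounded, possibly empty, intersection of finitely many
open or closed half-spaces of $M$. A bounded Boolean combination of half-spaces
is a finite disjoint union of polytopes. We identify a neighborhood of a point
of $M$ with a neighborhood of $0$ in $\R^n$, using the central projection for
$\Sp^n$ and the Klein model for $\Hy^n$. In this chart, polytopes are convex
Euclidean polytopes, the metric is smooth and is Euclidean at $0$, and the
stabilizer of $0$ is $SO(n)$. By compactness, the motions which move $0$ by a
small amount have uniformly bounded first and second derivatives near $0$.

The sets $A$ and $B$ are fixed from now on. Let $\cA_0$ be the algebra generated
by the open sets and the sets $gA$, $gB$ with $g\in G$. Let $\cA$ be the family
of sets $X$ with small boundary such that $X$ and $M\setminus X$ are countable
unions of members of $\cA_0$. This family is stable by motions, finite unions and
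differences. Its members have all the properties required of the pieces in theorem
\ref{th:main}.

Fix a non-empty compact set $Z\supset\partial A\cup\partial B$ of upper Minkowski
dimension less than $n$, and $\sigma\in(0,1]$ such that
$\dist(\cdot,Z)^{-\sigma}$ is locally integrable. A \emph{fragment} is a set
$gY\cap\Pi$, given together with $g\in G$, $Y\in\{A,B\}$ and a polytope $\Pi$
contained in a small ball. Its \emph{weight} is
$$
\int_\Pi\dist(x,gZ)^{-\sigma}\,d\mu(x).
$$
Motions preserve the volume and the weight of a fragment. Both quantities are
additive when $\Pi$ is cut into polytopes, and both vary continuously when a
cutting hyperplane sweeps across $\Pi$.

\begin{lem}[Pairing]\label{le:pairing}
Two finite families of fragments with the same total volume, having $N$ members
in all, can be cut and arranged into at most $N$ pairs of fragments of equal
volume, one from each side. Empty fragments are allowed.
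\end{lem}

\begin{proof}
Pair each null fragment with an empty one. Then take a fragment from each family.
If the volumes are equal, pair them. Otherwise pair the smaller one with a part
of the larger one, and repeat. Each pair reduces the number of remaining
fragments.
\end{proof}

Let $T$ be a finite alphabet whose letters are assigned motions, and let $T^\pm$
consist of the letters and their formal inverses. A word $w=s_l\cdots s_1$ in
$T^\pm$ acts from right to left. Its \emph{initial segments} are the words
$s_j\cdots s_1$ with $0\leq j\leq l$. A \emph{$T$-flow} is a family
$\phi=(\phi_s)_{s\in T^\pm}$ of functions $M\to\Z$ such that
$\phi_{s^{-1}}(sy)=-\phi_s(y)$. Its divergence and its \emph{load} are the
functions
$$
\dv\phi=\sum_{s\in T^\pm}\phi_s
\quad\text{and}\quad
\ell(\phi)=|\dv\phi|+\sum_{s\in T^\pm}|\phi_s|.
$$
The flow is \emph{carried} by a set if its load vanishes outside this set. For
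$F:M\to\Z$, we denote by $[F,w]$ the flow which, for every $y$, sends $F(y)$
units along the path $y,s_1y,\ldots,wy$. Its divergence is $F-F\circ w^{-1}$.

Suppose that the motion assigned to each letter $t$ of a second alphabet $T'$ is
given by a word $w_t$ in $T^\pm$. Then a $T'$-flow $\phi$ gives a $T$-flow with
the same divergence, namely
$$
\phi^*=\sum_{t\in T'}[\phi_t,w_t].
$$
We shall iterate this substitution indefinitely, so we cannot afford to lose any
constant factor in the load.

\begin{lem}[Substitution]\label{le:subst}
Let $\cW$ be a finite set of words in $T^\pm$, stable by taking initial segments.
Assume that $w_t=v_t^{-1}s_tu_t$ with $u_t,v_t\in\cW$ and $s_t\in T^\pm$, for
every $t\in T'$. Let $\phi$ be carried by a set $D$ whose images $wD$, $w\in\cW$,
are pairwise disjoint. Then $\phi^*$ is carried by the union of these images, and
$$
\ell(\phi^*)(wy)\leq\ell(\phi)(y)\qquad(w\in\cW,\ y\in D).
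$$
Moreover, on $D$, each $\phi^*_s\circ w$ is a fixed integer combination of the
components of $\phi$.
\end{lem}

\begin{proof}
Put $u_{t^{-1}}=v_t$ and $s_{t^{-1}}=s_t^{-1}$. For $y\in D$, the points $wy$,
$w\in\cW$, form a tree rooted at $y$. For each $t\in T'^\pm$, the signed amount
$\phi_t(y)$ travels in this tree from $y$ to $u_ty$, and leaves it by the letter
$s_t$. By disjointness, nothing else visits the tree. This proves the first and
the last assertions.

Let $I$ be the set of $t\in T'^\pm$ such that $w$ is an initial segment of $u_t$.
The amounts leaving $wy$ away from the root contribute at most
$\sum_{t\in I}|\phi_t(y)|$ to the load. If $w$ is empty, it only remains to add
$|\dv\phi(y)|$. Otherwise the divergence at $wy$ is zero, and the edge towards
the root contributes
$$
\Big|\sum_{t\in I}\phi_t(y)\Big|\leq|\dv\phi(y)|+\sum_{t\notin I}|\phi_t(y)|.
$$
In both cases the total is at most $\ell(\phi)(y)$.
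\end{proof}

\begin{lem}[From flows to bijections]\label{le:tokens}
Let $P,Q,U\in\cA$ with $P,Q\subset U$. Let $\phi$ be a $T$-flow carried by $U$,
with load at most an integer $L$ and with $\dv\phi=\one_P-\one_Q$. Assume that
$\{\phi_s=j\}\in\cA$ for all $s$ and all $j\neq0$. Then there is a bijection
$$
(P\times\{0\})\cup(U\times\{1,\ldots,L\})\longrightarrow
(Q\times\{0\})\cup(U\times\{1,\ldots,L\})
$$
which, on each set of a finite partition into sets $X\times\{i\}$ with $X\in\cA$,
has the form $(y,i)\mapsto(sy,i')$, where $s$ is in $T^\pm$ or is the identity.
\end{lem}

\begin{proof}
View the left hand side as $L+\one_P(y)$ numbered tokens at each $y\in U$. Going
through $T^\pm$ in a fixed order, send the next $\max(\phi_s(y),0)$ tokens to
$sy$, and leave the remaining ones in place. There are now
$L+\one_P(y)-\dv\phi(y)=L+\one_Q(y)$ tokens at $y$. Renumber them in the order
given by the letter which brought them and by their former number. Each decision
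depends on finitely many translates of $\one_P$, $\one_Q$ and the $\phi_s$.
\end{proof}

\section{Self-reproducing systems of motions}
\label{se:stations}

The parameters are chosen in the following order. First we fix an integer $m$
such that
\begin{equation}\label{eq:m}
m\sigma/2>4n+4,
\end{equation}
and we set $J=m+4$ and $H=4^{J+3}$. The constants $C$, $c$ and those in $O(\cdot)$
depend only on $n$ and $m$. Next we take a large integer $q$ and set
$\lambda=q^{-m}$. The constants $C_q$ and those in $O_q(\cdot)$ may also depend on
$q$. Then we take $\omega>0$ small enough in terms of $q$. Finally
$r_0\in(0,\omega^2]$ is arbitrary, and
$$
r_k=\lambda^kr_0,\qquad\omega_k=2^{-k}\omega,\qquad\text{so that }r_k\leq\omega_k^2.
$$

\subsection{Stations}

Define the small angle $\alpha>0$ by $2-2\cos\alpha=1/q$. For $2\leq i\leq n$, let
$\rho_i$ be the rotation of $\R^n$ by $\alpha$ in the plane $(e_1,e_i)$. In
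operator norm, $\|\rho_i-I\|=q^{-1/2}$. Our alphabet is
$$
T=\{t_e:e\in E\}\cup\{R_2,\ldots,R_n\},\qquad E=\{e_1,\ldots,e_n,4e_1,He_2\}.
$$
We abbreviate $t_i=t_{e_i}$, $d=t_{4e_1}$ and $h=t_{He_2}$. It is convenient to
use $R_1$ and $\rho_1$ as other names for $R_2$ and $\rho_2$.

A \emph{station of depth $k$} consists of a center $x_*$ in the chart, with
$|x_*|+q^3r_k\leq q^3r_0$, and of an assignment of motions to the letters of $T$
such that, in the coordinates $y=(x-x_*)/r_k$,
\begin{gather}
|t_e(0)-e|<q^{-3},\qquad|R_i(0)|<q^{-3},\label{eq:S1}\\
\|t_e'(0)-I\|<\omega_k,\qquad
\|R_i'(0)-\rho_i\|<(2-2^{-k})\sqrt\omega.\label{eq:S2}
\end{gather}
Here a prime denotes the derivative. When working with a station, we always use
these coordinates. Its \emph{room} and the left part of its room are
$$
D=\{|y|\leq q^3\}\quad\text{and}\quad D^-=\{y\in D:y_1<-1/2\}.
$$
Its \emph{dock} is the ball $\{|y+He_1|<1\}\subset D^-$.

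For $k=0$ and $x_*=0$, the conditions above ask that each letter lie in a certain
open subset of $G$. These subsets are not empty: take $R_i=\rho_i$, and for $t_e$
the transvection sending $0$ to the point $r_0e$ of the chart, whose derivative is
$I+O(r_0)$.

To a station we attach the \emph{ideal} Euclidean motions
$$
\bar t_e(y)=y+t_e(0),\qquad\bar R_i(y)=\rho_iy+R_i(0),
$$
and we denote by $\bar w$ the corresponding value of a word $w$. On
$\{|y|\leq q^4\}$, the second derivatives of the letters and of their inverses
are $O(r_k)$. Hence their first derivatives vary there by $O_q(\omega_k^2)$, and
each letter is within $C_q\sqrt\omega$ of its ideal version. Since ideal motions
are isometries, the errors add up along a word. Thus, for $\omega$ small,
\begin{equation}\label{eq:ideal}
|w(y)-\bar w(y)|\leq C_q\sqrt\omega\leq q^{-J}
\qquad\text{if $y\in D$ and $w$ has length at most $q^3$.}
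\end{equation}
All the words considered in this section and in the next one have length
$O(q^2)$.

\subsection{Small translations}

Fix a station. An \emph{elementary word} is a word $R_i^{-a}t_i^{\pm1}R_i^a$ with
$1\leq i\leq n$ and $|a|\leq J$. Ideally, it is the translation by
$\pm\rho_i^{-a}t_i(0)$, whatever the value of $R_i(0)$.

The matrix $2I-\rho_i-\rho_i^{-1}$ is $q^{-1}$ times the orthogonal projection on
the plane of $\rho_i$. For $1\leq j\leq J$, we expand its $j$-th power as a sum of
$4^j$ signed powers of $\rho_i$. This gives a product $\beta_{ij}$ of $4^j$
elementary words which is ideally the translation by $q^{-j}\eta_i$, where
$\eta_i$ is the projection of $t_i(0)$ on that plane. We call $\beta_{ij}^{\pm1}$ a
\emph{block of level $j$}. Since $|\eta_i-e_i|<q^{-3}$, the matrix $V$ with
columns $\eta_1,\ldots,\eta_n$ is close to the identity.

Let $|z|\leq2$. We set $[z]_0=0$. For $1\leq j\leq J$, we define $[z]_j$ by
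rounding each coordinate of $V^{-1}z$ towards zero to a multiple of $q^{-j}$, and
applying $V$. Then
\begin{equation}\label{eq:digits}
[z]_j\in q^{-j}V\Z^n,\qquad|z-[z]_j|\leq Cq^{-j},\qquad
[z]_j-[z]_{j-1}=q^{-j}\sum_{i=1}^nc_{ij}\eta_i,
\end{equation}
with integers $|c_{ij}|\leq3q$. Let $\pi(z)$ be the word which applies the
$\beta_{ij}^{c_{ij}}$ in order of increasing level.

\begin{lem}\label{le:digits}
The word $\pi(z)$ is a product of $O(q)$ elementary words, and is ideally the
translation by $[z]_J$. After any number of these elementary words, the ideal
displacement is at most $H/16$. If $|z|\leq H\lambda$, then $\pi(z)$ contains no
block of level $1$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:digits}. In the basis $(\eta_i)$, each
complete block moves one coordinate monotonically towards that of $z$. So complete
blocks account for a displacement at most $4$, and an incomplete block adds at most
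$2\cdot4^J$. Finally, if $|z|\leq H\lambda$ then $|V^{-1}z|<1/q$, and $[z]_1=0$.
\end{proof}

\subsection{Reproduction}

We now build stations of depth $k+1$ from a station of depth $k$. The candidates
for their centers are the points of
$$
X=\Delta\Z^n\cap\Big[\frac1{8n},\frac1{4n}\Big]^n,\qquad\text{where }\Delta=10q^3\lambda.
$$
Fix $x\in X$. To each $t\in T$ we attach a word $\iota_t$ and a vector $z_t$:
$$
\iota_t\text{ is empty and }z_t=\lambda e\quad\text{if }t=t_e,\qquad
\iota_t=R_i\text{ and }z_t=x-\bar R_ix\quad\text{if }t=R_i.
$$
The word $\pi(z_t)\iota_t$ would be a suitable new value for $t$, but its path
visits the same places many times. We therefore stretch it out. Give to the
letters distinct numbers $p_t\in\{q^2,2q^2,\ldots,|T|q^2\}$. Write
$\pi(z_t)=\varepsilon_l\cdots\varepsilon_1$ as a product of elementary words, and
set
\begin{equation}\label{eq:route}
u_t=(d\varepsilon_l)\cdots(d\varepsilon_1)\,h\,d^{\,p_t}\iota_t,\qquad
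v_t=d^{\,p_t+l}h^2,\qquad
w_t=v_t^{-1}hu_t.
\end{equation}
The path goes out along the first axis, performs $\pi(z_t)$ at height $H$ while
drifting further out, and comes back at height $2H$. Let $\cW_x$ be the set of
initial segments of all the $u_t$ and $v_t$. It has $O(q^2)$ elements.

\begin{lem}[Reproduction]\label{le:repro}
The center $x$ and the assignment $t\mapsto w_t$ define a station of depth $k+1$.
\end{lem}

\begin{proof}
The new room lies inside the old one, which gives the condition on the center.
The letters $d$ and $h$ have total exponent zero in $w_t$, so that
$\bar w_t(y)=\bar\iota_t(y)+[z_t]_J$. By \eqref{eq:ideal} and \eqref{eq:digits},
$$
w_{t_e}(x)=x+\lambda e+O(q^{-J}),\qquad w_{R_i}(x)=x+O(q^{-J}).
$$
Since $q^{-J}=q^{-4}\lambda$, this gives \eqref{eq:S1} in the new coordinates.

We turn to the derivatives, which are not affected by the change of scale. Put
$\Omega_e=t_e'(0)-I$. Along the path, the derivative of $t_e^{\pm1}$ is
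$I\pm\Omega_e+O_q(\omega_k^2)$, and that of $R_i^{-a}t_i^{\pm1}R_i^a$ is
$$
R_i'(0)^{-a}(I\pm\Omega_{e_i})R_i'(0)^a+O_q(\omega_k^2)
=I\pm\rho_i^{-a}\Omega_{e_i}\rho_i^a+O_q(\sqrt\omega\,\omega_k).
$$
It follows first that
$$
\|w_{R_i}'(x)-R_i'(0)\|\leq C_q\omega_k\leq2^{-k-1}\sqrt\omega,
$$
which gives the second half of \eqref{eq:S2} at depth $k+1$.

For $t=t_e$, we multiply the above expansions. The first order terms coming from
$d$ and $h$ cancel, and we are left with
$$
w_t'(x)=I+\sum_{i,j}c_{ij}\,\Lambda_i^j(\Omega_{e_i})+O_q(\sqrt\omega\,\omega_k),
\qquad
\Lambda_i(\Omega)=2\Omega-\rho_i\Omega\rho_i^{-1}-\rho_i^{-1}\Omega\rho_i.
$$
The operator $\Lambda_i$ is the product of the two operators
$\Omega\mapsto\Omega-\rho_i^{\pm1}\Omega\rho_i^{\mp1}$, so its norm is at most
$4/q$. By lemma \ref{le:digits}, only levels $j\geq2$ occur. The sum has thus norm
at most
$$
3nq\sum_{j\geq2}(4/q)^j\omega_k\leq C\omega_k/q.
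$$
For $q$ large and then $\omega$ small, we get $\|w_t'(x)-I\|<\omega_k/2$.
\end{proof}

We call this station the \emph{child} at $x$. In the coordinates of the parent, its
room $D_x$ is the closed ball of center $x$ and radius $q^3\lambda=\Delta/10$.

\subsection{Disjointness of the paths}

Let $\cR(x)=\{\bar wx:w\in\cW_x\}$. We first consider the paths of a single child.

\begin{lem}\label{le:self}
The points $\bar wx$, $w\in\cW_x$, have a positive first coordinate and norm
$O(q^2)$. Distinct words give points at distance at least $cq^{-1/2}$.
\end{lem}

\begin{proof}
By \eqref{eq:S1}, the error accumulated by $O(q^2)$ letters $d$ is $O(1/q)$. The
points fall into four groups. The first assertion will be clear from their
description.

\emph{The low row} consists of points $\bar d^{\,j}\xi$, where $\xi$ is one of
$x,\bar R_2x,\ldots,\bar R_nx$. The map $\bar R_i$ changes the $i$-th coordinate of
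$x$ by $x_1\sin\alpha+O(1/q)$, while the other rotations change it by $O(q^{-3})$.
So the distances between the points $\xi$ lie between $cq^{-1/2}$ and $Cq^{-1/2}$.
Since $\bar d$ is a translation of length about $4$, this row is
$cq^{-1/2}$-separated. Its second coordinates are within $1$ of $0$.

\emph{The high row} consists of points $\bar d^{\,j}\bar h^2x$. They are
$1$-separated, and their second coordinates are within $1$ of $2H$. We add to this
group the point $\bar hx$, which is within $1$ of $He_2$.

\emph{The middle row} consists, for each $t\in T$, of the points
$$
a_1=\bar h\bar d^{\,p_t}\bar\iota_tx,\qquad b_j=\bar\varepsilon_ja_j,\qquad
a_{j+1}=\bar db_j\qquad(1\leq j\leq l).
$$
By lemma \ref{le:digits}, their second coordinates are within $H/8$ of $H$ and
their first coordinates are $4p_t+O(q)$. So they are far from the first two groups,
and from the points attached to another letter. Moreover $|a_j-b_j|$ is close to
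$1$. Hence the first coordinates of $a_{j+1}$ and $b_{j+1}$ exceed those of $a_j$
and $b_j$ by more than $1$. This row is thus $\frac12$-separated.

\emph{The remaining points} are those visited inside an elementary word
$\varepsilon_j=R_i^{-a}t_i^{\pm1}R_i^a$. They are the $\bar R_i^ba_j$ and
$\bar R_i^bb_j$, where $b\neq0$ runs between $0$ and $a$, and where we may take
$i\geq2$. The first three groups lie within $O(1)$ of the first axis, and a point
of the middle row is $se_1+O(1)$ with $s\geq q^2$. Its image by $\bar R_i^b$ is
$s\rho_i^be_1+O(1)$. The unit vectors $e_1$ and $\rho_i^be_1$, for $2\leq i\leq n$
and $0<|b|\leq J$, make mutual angles between $cq^{-1/2}$ and $Cq^{-1/2}$. Hence
such an image is at distance at least $cq^{3/2}$ from the first three groups, and
from the images with another pair $(i,b)$. Two images with the same pair $(i,b)$ are
$\frac12$-separated, since $\bar R_i^b$ is an isometry.
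\end{proof}

The next statement says that the number of children which can work at the same time
falls short of $\lambda^{-n}$ only by a power of $q$ which does not depend on $m$.

\begin{prop}[Many children with disjoint paths]\label{pr:children}
There is a set $X'\subset X$ with $|X'|\geq c\,q^{-4n-4}\lambda^{-n}$ such that the
sets $wD_x$, for $x\in X'$ and $w\in\cW_x$, are pairwise disjoint and contained in
$D\setminus D^-$.
\end{prop}

\begin{proof}
We claim that for every $y\in\R^n$,
\begin{equation}\label{eq:count}
\big|\{x\in X:\dist(y,\cR(x))\leq\Delta\}\big|\leq Cq^{n+2}.
\end{equation}
For $2\leq i\leq n$ and $0\leq j\leq J$, put
$$
F_{ij}(x)=\bar R_ix+[x-\bar R_ix]_j.
$$
Every point of $\cR(x)$ is of the form $\gamma(x)$ or $\gamma(F_{ij}(x))$, where
$\gamma$ belongs to a family of $O(q^{n+2})$ Euclidean isometries which does not
depend on $x$. This is clear for the initial segments of the $v_t$, and for those of
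the $u_{t_e}$, which do not depend on $x$. A non-empty initial segment of $u_{R_i}$
consists of $R_i$, of all the blocks up to some level $j\geq0$, and of
\begin{itemize}
\item at most one letter $h$ and some letters $d$, with $O(q^2)$ possibilities;
\item some complete blocks of level $j+1$, with $O(q^n)$ possibilities;
\item an initial segment of one more block, with $O(1)$ possibilities.
\end{itemize}
Since ideal translations commute, the point has the announced form.

It remains to see that for any $y$, only $O(1)$ points $x\in X$ satisfy
$|F_{ij}(x)-y|\leq\Delta$. By \eqref{eq:digits} we have $|F_{ij}(x)-x|\leq Cq^{-j}$,
so such a point satisfies $|x-y|\leq\Delta+Cq^{-j}$. If $q^{-j}\leq\Delta$, we are
done. Otherwise $x-\bar R_ix$ is within $Cq^{-j}$ of $y-\bar R_iy$, so that the
lattice point $[x-\bar R_ix]_j$ can take only $O(1)$ values. Each value confines
$\bar R_ix$, and hence $x$, to a ball of radius $\Delta$. This proves
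\eqref{eq:count}.

Join two points $x,x'\in X$ when $\dist(\cR(x),\cR(x'))\leq\Delta$. Since
$|\cR(x)|=O(q^2)$, the degrees of this graph are $O(q^{n+4})$. As
$|X|\geq cq^{-3n}\lambda^{-n}$, a greedy choice gives an independent set $X'$ of the
required size. By lemma \ref{le:self}, all the points $\bar wx$ with $x\in X'$ and
$w\in\cW_x$ are then $\Delta$-separated. By \eqref{eq:ideal}, the set $wD_x$ lies
within $\Delta/5$ of $\bar wx$. This gives the disjointness, and the inclusion
follows from the first assertion of lemma \ref{le:self}.
\end{proof}

\section{Reduction of a pair of sets}
\label{se:reduction}

A \emph{task} for a station of depth $k$ is a pair $(P,Q)$ of fragments of equal
volume, each of weight at most $r_k^{n-\sigma}$, whose polytopes lie in the dock. A
station can do most of its task by itself and pass the rest on to its children.

\begin{prop}[One step]\label{pr:step}
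Given a station of depth $k$ and a task $(P,Q)$, there exist tasks $(P_x,Q_x)$ for
the children $x\in X'$, and a $T$-flow $\psi$ of load at most $C_q$, carried by
$D^-\cup\bigcup_{x\in X'}D_x^-$, such that
\begin{equation}\label{eq:step}
\dv\psi=\one_P-\one_Q-\sum_{x\in X'}(\one_{P_x}-\one_{Q_x}).
\end{equation}
Each component of $\psi$ is a signed sum of at most $C_q$ indicators of fragments of
weight at most $r_k^{n-\sigma}$, with polytopes in $D$.
\end{prop}

\begin{proof}
We proceed in three steps.

\textbf{Step 1: matching the bulk.} Write $P=gY\cap\Pi$, and consider a grid of
half-open cubes of side $\sqrt\lambda$. Call a cube \emph{full} if it is contained in
$P$. A cube which meets $P$ without being full either meets $\partial\Pi$, or is
contained in $\Pi$ and meets $gZ$. By convexity, there are $O(\lambda^{(1-n)/2})$
cubes of the first kind, whatever the number of faces of $\Pi$. Each cube of the
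second kind contributes at least $c(\sqrt\lambda\,r_k)^{n-\sigma}$ to the weight, so
there are $O(\lambda^{(\sigma-n)/2})$ of them.

The same holds for $Q$. The density of $\mu$ is constant on the dock up to a factor
$1+O(r_k)$, and $\mu(P)=\mu(Q)$. Hence the numbers of full cubes of $P$ and of $Q$
differ by $O(\lambda^{(\sigma-n)/2})$. We pair as many of them as possible.

For a pair $S\subset P$, $S'=S+z\subset Q$, let $\gamma=\pi(z)$. We match
$S\cap\gamma^{-1}S'$ with $\gamma S\cap S'$, and put the flow
$[\one_{S\cap\gamma^{-1}S'},\gamma]$ into $\psi$. By \eqref{eq:ideal} and
\eqref{eq:digits}, the maps $\gamma^{\pm1}$ are within $\lambda$ of the translations
by $\pm z$. The unmatched sets $S\setminus\gamma^{-1}S'$ and $S'\setminus\gamma S$
thus lie within $\lambda$ of $\partial S$ and $\partial S'$ respectively. Each of them
is a disjoint union of at most $2n$ polytopes.

\textbf{Step 2: cutting what is left.} We cut all the unmatched fragments along a
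grid of cubes of diameter $\lambda/2$. The number of resulting fragments is at most
$$
C\lambda^{(\sigma-n)/2}\lambda^{-n/2}+C\lambda^{-n/2}\lambda^{(1-n)/2}
\leq C\lambda^{\sigma/2-n}.
$$
On each side their total weight is at most $r_k^{n-\sigma}$. So at most
$2\lambda^{\sigma-n}$ further cuts bring every weight down to at most
$r_{k+1}^{n-\sigma}$. The two sides still have the same total volume. By lemma
\ref{le:pairing}, we can arrange them into at most
$Cq^{-m\sigma/2}\lambda^{-n}$ pairs of equal volume. By \eqref{eq:m} and proposition
\ref{pr:children}, this is less than $|X'|$ for $q$ large. Adding empty pairs, we
index them as $(\hat P_x,\hat Q_x)$, $x\in X'$.

\textbf{Step 3: delivery.} The dock of the child at $x$ is the ball of center
$x-\lambda He_1$ and radius $\lambda$. If $\hat P_x$ is empty, let $P_x$ be empty.
Otherwise pick a point $a$ in its polytope and set
$$
\gamma_x=t_1^H\,\pi\big(x-\lambda He_1-Ht_1(0)-a\big),\qquad P_x=\gamma_x\hat P_x.
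$$
The argument of $\pi$ has norm at most $2$, because $|a+He_1|<1$. By
\eqref{eq:ideal} and \eqref{eq:digits}, the polytope of $P_x$ lies within
$\lambda/2+Cq^{-J}<\lambda$ of $x-\lambda He_1$. We define $\gamma'_x$ and $Q_x$ in the
same way from $\hat Q_x$. Then $(P_x,Q_x)$ is a task for the child. We add
$[\one_{\hat P_x},\gamma_x]-[\one_{\hat Q_x},\gamma'_x]$ to $\psi$, and this gives
\eqref{eq:step}.

The number and the lengths of the words used are at most $C_q$. This gives the bound
on the load and the form of the components. By lemma \ref{le:digits}, the path of a
word $\pi(z)$ starting from the dock stays within $H/4$ of $-He_1$, since the
rotations inside an elementary word move these points by $O(q^{-1/2})$. The path of
$t_1^H$ then visits points close to $x-je_1$ for $j=H,\ldots,1$, which lie in $D^-$,
and ends in the dock of the child, which lies in $D_x^-$.
\end{proof}

\section{A proof of the main theorem}
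\label{se:proof}

\subsection{Summing over all scales}

\begin{prop}[A bounded flow for every task]\label{pr:flow}
There is an integer $L$, independent of $r_0$, such that for every station of depth
$0$ and every task $(P,Q)$ there is a $T$-flow $\phi$, carried by the room, with
$$
\dv\phi=\one_P-\one_Q,\qquad\ell(\phi)\leq L,\qquad
\{\phi_s=j\}\in\cA\quad(s\in T^\pm,\ j\neq0).
$$
\end{prop}

\begin{proof}
Iterating proposition \ref{pr:step}, we obtain a tree of stations $v$, each with a
room $D_v$, a task $(P_v,Q_v)$ and a flow $\psi_v$ in its own letters. Let
$v_0,v_1,\ldots,v_k=v$ be the line of descent of $v$. The \emph{cells} of $v$ are the
sets
$$
w_1w_2\cdots w_kD_v,\qquad w_j\in\cW_{v_j},
$$
where $w_j$ is evaluated with the letters of $v_{j-1}$. Let $K_k$ be the union of all
the cells of depth $k$, which is compact. Let $K_k^-\subset K_k$ be the union of the
corresponding images of the sets $D_v^-$. By proposition \ref{pr:children} and
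induction, the cells of a given depth are pairwise disjoint, and
$$
K_{k+1}\subset K_k\setminus K_k^-.
$$
So the sets $K_k^-$ are pairwise disjoint, and disjoint from $K=\bigcap_kK_k$. Since
$\mu(D_v^-)\geq\mu(D_v)/4$, we also have
\begin{equation}\label{eq:volume}
\mu(K_k)\leq(3/4)^k\mu(K_0).
\end{equation}

For each $v$ of depth $k$, rewrite $\psi_v$ in the letters of $v_0$ by $k$ successive
substitutions, and let $\phi^k$ be the sum of the resulting flows. Lemma
\ref{le:subst} applies to each substitution, by \eqref{eq:route} and proposition
\ref{pr:children}. Therefore $\phi^k$ has load at most $C_q$, with the constant of
proposition \ref{pr:step}, and is carried by $K_k^-\cup K_{k+1}^-$. At each point, at
most two terms of the series
$$
\phi=\sum_{k\geq0}\phi^k
$$
are non-zero. Hence $\phi$ is a flow of load at most $2C_q$, and it vanishes on $K$.

By \eqref{eq:step}, we have $\dv\phi^k=f_k-f_{k+1}$, where $f_k$ is the sum of the
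$\one_{P_v}-\one_{Q_v}$ over the stations of depth $k$. The function $f_k$ vanishes
outside $K_k^-$, so at any given point it is non-zero for at most one $k$. It follows
that $\dv\phi=f_0$ at every point.

It remains to study the level sets. Outside $K_k$, the flow $\phi$ coincides with
$\sum_{j<k}\phi^j$, whose components are finite combinations of indicators of
fragments. Since $\phi=0$ on $K$, every level set of $\phi_s$, including the zero
level, is a countable union of members of $\cA_0$. So is its complement.

To bound the boundaries, let $gY\cap\Pi$ be a fragment occurring in a flow $\psi_v$ of
depth $j$, and let $\delta\leq r_j$. A point within $\delta$ of its boundary is either
within $\delta$ of $\partial\Pi$, or lies in $\Pi$ and is within $\delta$ of $gZ$. By
convexity and by the bound on the weight, these points have volume at most
$$
C_q\,\delta\,r_j^{n-1}+\delta^\sigma r_j^{n-\sigma}\leq C_q(\delta/r_j)^\sigma\mu(D_v).
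$$
By the last assertion of lemma \ref{le:subst}, the part of $\phi^j_s$ in any cell of
depth $j$ is a combination of indicators of at most $C_q$ congruent copies of such
fragments. Take $\delta=r_k$. The $\delta$-neighborhood of $K_k$ has volume at most
$C\mu(K_k)$. Hence the $\delta$-neighborhood of the discontinuity set of $\phi_s$ has
volume at most
$$
C\mu(K_k)+C_q\sum_{j<k}\lambda^{\sigma(k-j)}\mu(K_j)\leq C_q(3/4)^k\mu(K_0),
$$
by \eqref{eq:volume} and since $\lambda^\sigma\leq1/2$. As $r_k=\lambda^kr_0$, this
decays like a positive power of $\delta$. The non-zero level sets therefore have
small boundary.
\end{proof}

\subsection{The equidecomposition}

\begin{proof}[Proof of theorem \ref{th:main}]
The sets $A$ and $B$ have positive volume and null boundary, so they have interior
points. Let $U$ be the cube $[-q^3r_0,q^3r_0]^n$ of the chart. Since $L$ does not
depend on $r_0$, we may choose $r_0$ so small that the interiors of $A$ and of $B$ each
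contain $L$ disjoint congruent copies of $U$. We also fix disjoint polytopes
$\Pi_1,\ldots,\Pi_b$ which cover $A\cup B$, each so small that its closure can be moved
into the dock of depth $0$ and center $0$, and that
$\int_{\Pi_i}\dist(\cdot,Z)^{-\sigma}d\mu\leq r_0^{n-\sigma}$.

We need from $\Gamma$ the following motions:
\begin{itemize}
\item the letters of a station of depth $0$ with center $0$;
\item motions $g_1,\ldots,g_L$ and $g'_1,\ldots,g'_L$ such that the $g_jU$ are disjoint
subsets of $A$ and the $g'_jU$ are disjoint subsets of $B$;
\item for each $i\leq b$, a motion taking $\Pi_i$ into the dock.
\end{itemize}
All these requirements are met when each of these motions lies in a suitable non-empty
open subset of $G$. This defines $\cO_1,\ldots,\cO_p$. Choose an element of $\Gamma$ in
each of them.

The sets $A'=A\setminus\bigcup_jg_jU$ and $B'=B\setminus\bigcup_jg'_jU$ have the same
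volume. Cut the $\Pi_i$ along the $4nL$ hyperplanes bounding the copies of $U$, and apply
lemma \ref{le:pairing}. We obtain partitions of $A'$ and $B'$ into $I$ pairs of fragments
of equal volume, where $I$ is bounded independently of the chosen elements. Moved into
the dock, these pairs become tasks $(P_1,Q_1),\ldots,(P_I,Q_I)$.

Put $\mathcal{U}=U\times\{1,\ldots,L\}$. By moving each point once, we identify $A$ and
$B$ with the formal disjoint unions
$$
P_1\sqcup\cdots\sqcup P_I\sqcup\mathcal{U}
\quad\text{and}\quad
Q_1\sqcup\cdots\sqcup Q_I\sqcup\mathcal{U}.
$$
Proposition \ref{pr:flow} and lemma \ref{le:tokens} give bijections
$P_i\sqcup\mathcal{U}\to Q_i\sqcup\mathcal{U}$. We apply them one after the other, leaving
the other summands fixed. The result is a bijection $A\to B$ which moves each point by a
word of length at most $I+2$ in the $p$ chosen elements and their inverses. The set on
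which a given word is used belongs to $\cA$, and there are at most $(2p+1)^{I+2}$ such
words.
\end{proof}

\section{Which groups square the circle?}
\label{se:conseq}

Let us say that $\Gamma$ has the \emph{equidecomposition property} if any two sets with
small boundary and the same positive volume are $\Gamma$-equidecomposable with measurable
pieces. Theorem \ref{th:main} determines all the groups with this property on the
two-sphere, and all those in the plane which have infinitely many rotation angles.

\begin{cor}[The sphere and the plane]\label{co:class}
A subgroup of $SO(3)$ has the equidecomposition property on $\Sp^2$ if and only if it is
dense. A group of motions of $\R^2$ with infinitely many rotation angles has the
equidecomposition property if and only if it fixes no point.
\end{cor}

\begin{proof}
Applying the property to two small balls of the same radius, we see that every orbit must
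be dense. In the plane this excludes a fixed point. On the sphere, the closure of the
group is then transitive, so it has dimension at least $2$ and equals $SO(3)$.

Conversely, by theorem \ref{th:main}, we only have to check that a plane group with
infinitely many angles and no fixed point is dense. It contains a non-trivial rotation $g$
and a conjugate $g'$ with another center. Then $g'g^{-1}$ is a translation by a vector
$v\neq0$. By conjugation, the group contains the translations by a dense subset of the
circle of radius $|v|$. Its closure thus contains all translations, and its angles are
dense.
\end{proof}

For instance, the two maps $z\mapsto z+1$ and $z\mapsto\frac{3+4i}{5}z$ of the complex
plane generate a group which squares the circle with Borel, Jordan measurable pieces. All
its elements have rational coefficients, whereas rational translations alone cannot square
the circle, by \cite{Gardner}.

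The rotations are essential in theorem \ref{th:main}, and so is the assumption $n\geq2$.
This follows from the classical small divisor obstruction, which we recall.

\begin{prop}[Generic translations fail]\label{pr:translations}
Let $A,B\subset\R^n$ be bounded and measurable, with $\mu(A\triangle B)>0$, and let $p>n$.
For a comeagre set of $(u_1,\ldots,u_p)\in(\R^n)^p$, the group generated by the $u_i$ is
dense in $\R^n$ and does not equidecompose $A$ and $B$ with measurable pieces.
\end{prop}

\begin{proof}
Density is generic by Kronecker's theorem. Let $f=\one_A-\one_B$. A measurable
equidecomposition by vectors $\gamma_j$ of the group gives
$\hat f(\xi)=\sum_j(1-e^{-2\pi i\xi\cdot\gamma_j})\hat\one_{A_j}(\xi)$. Hence, for some
constant $\kappa$,
\begin{equation}\label{eq:fourier}
|\hat f(\xi)|\leq\kappa\max_i\dist(\xi\cdot u_i,\Z)\qquad(\xi\in\R^n).
\end{equation}
Since $\hat f$ is analytic and not identically zero, there is a sequence $\xi_k\to\infty$
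with $\hat f(\xi_k)\neq0$. For each $l$, the tuples such that
$\max_i\dist(\xi_k\cdot u_i,\Z)<|\hat f(\xi_k)|/k$ for some $k\geq l$ form a dense open
set. On the intersection of these sets, \eqref{eq:fourier} fails for every $\kappa$.
\end{proof}

\begin{rmk}[The boundary assumption]
In the plane, some assumption on the boundaries is needed even for $\Gamma=G$, see
\cite{L03}. On the sphere, a spectral gap would give measurable equidecompositions with no
such assumption, by \cite{GMP22}. Our argument does not prove a spectral gap, and it says
nothing about general measurable sets: it is the smallness of the boundaries which leaves
room for the disjoint paths of proposition \ref{pr:children}.
\end{rmk}

\end{document}
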